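\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\cyl}{cyl}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\eps}{\varepsilon}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\E{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\A{\mathcal{A}}
\def\BB{\mathbf{B}}
\def\one{\mathbf{1}}

\begin{document}

\title{Strict convexity of the flow constant in three-dimensional first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We give the edges of $\ZZ^d$ independent and identically distributed capacities, bounded away from zero and infinity. The flow constant $\nu(v)$ is the asymptotic maximal flow per unit area in the direction $v$, and it defines a norm. We prove that this norm is strictly convex when $d=3$, provided the smallest possible capacity has probability less than $1-p_c(d)$. This includes all atomless laws in the class considered. Hence the associated Wulff crystal has a $C^1$ boundary, and in every direction a minimal cutset with planar boundary is macroscopically planar. In all dimensions $d\geq3$, we prove under the same hypotheses that the Wulff crystal has no corner, so that it is not a polytope.

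\section{Introduction}

Kesten \cite{K} introduced a version of first passage percolation in which paths are replaced by surfaces. Each edge of $\ZZ^d$ receives a random capacity, and one studies the maximal flow through a large box, or equivalently the cheapest surface that cuts the box in two. The laws of large numbers of Kesten and Zhang \cite{Z} concern boxes parallel to the axes. Rossignol and Th\'eret \cite{RT} constructed the limit $\nu(v)$ for every direction $v$, and observed that a weak triangle inequality makes $\nu$ convex. This function governs the macroscopic theory. For instance, minimal cutsets in a general domain approach the set of minimizers of the surface energy with density $\nu$ \cite{CT}. It is also the zero temperature surface tension of the disordered Ising ferromagnet, whose interfaces are studied in \cite{BGP,DG}.

The first question about $\nu$ is whether the triangle inequality is strict. If it is not, a folded surface can cost as little as a flat one, and the variational problem may fail to determine the cutset even when its boundary is planar. Strict convexity holds in smooth periodic media \cite{CGN}. On a lattice, however, periodic capacities always give a polyhedral norm \cite{CK}, so strict convexity has to come from the randomness. For $d=2$, duality turns the question into the classical one about the limit shape. Large atoms create flat edges there \cite{DL}, and a recent preprint of OpenAI \cite{OAI} proves strict convexity for exponential weights (see \cite{JRS} for subsequent work on differentiability). For $d\geq3$, we know of no i.i.d.\ law for which the unit ball of $\nu$ had been shown not to be a polytope.

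Our main result, Theorem \ref{thm:main}, is that $\nu$ is strictly convex in dimension three for a general class of laws. Theorem \ref{thm:corner} excludes flat pieces of full dimension for every $d\geq3$.

Let us outline the argument. We measure by a number $\kappa$ the cost of pushing an arbitrary surface across a box of a given size. Randomness forces $\kappa$ to grow like a power of this size. Suppose that the unit ball of $\nu$ has a flat piece. Minimal surfaces whose normals are extreme points of this piece are very straight, so little entropy is needed to make them pass through prescribed places. In this way we plant many of them in a single environment, and we show that together they are optimal up to an error $o(\kappa)$. Their intersections can then be used to push any other surface almost for free, and $\kappa$ grows too slowly. When the flat piece is only a segment, these intersections are long prisms, and we have to close their ends. Either the planted surfaces are rough along the prisms and close them on their own, or the prisms can be made so long that the cost of the ends does not matter.

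Several ideas have antecedents. The planar proof in \cite{OAI} also measures defects against a calibration (the cocycle of \cite{DH}), uses geodesics directed at the ends of a flat edge, and plays a recursion between scales against a lower bound. It proceeds by cutting and reconnecting paths. For surfaces such surgery has a cost proportional to the perimeter, and our pushing and planting arguments are designed to avoid it. Calibrations and density estimates are classical for plane-like minimizers \cite{CdlL,CGN,CDV}. Our sequential couplings follow Marton \cite{Mar}, and the lower bound on $\kappa$ is a change of measure in the spirit of \cite{WA,Ch}.

Sections \ref{sec:def} and \ref{sec:results} contain the definitions and the statements. Section \ref{sec:surf} constructs minimal surfaces with an extreme normal. Section \ref{sec:push} studies $\kappa$, and section \ref{sec:plant} contains the planting argument. The two theorems are proved in sections \ref{sec:corner} and \ref{sec:edge}.

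\section{Definitions and notations}
\label{sec:def}

\subsection{Maximal flows}

The capacities $t(e)$ of the edges of $\ZZ^d$ are i.i.d.\ under $\PP$, with distribution function $F$. For a set of edges $E$, let $V(E)=\sum_{e\in E}t(e)$. We identify a region of $\RR^d$ with the vertices it contains. Let $I$ be a hyperrectangle with unit normal $v$, and let $\cyl(I,h)=I+[-h,h]v$. As in \cite{RT}, $\phi(I,h)$ is the maximal flow in this cylinder from bottom to top, and $\tau(I,h)$ is the maximal flow from the lower half of its boundary to the upper half. We write $p_c(d)$ for the critical parameter of bond percolation, $\HH^{d-1}$ for Hausdorff measure, and $(e_i)$ for the canonical basis.

\subsection{Ground states and excess}

For $A\subset\ZZ^d$, let $\partial A$ be its edge boundary. We call $A$ a \emph{ground state} for $t$ if no modification at finitely many vertices lowers $V(\partial A)$. We say that $A$ \emph{splits} a region if the region meets both $A$ and $A^c$.

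For a finite set $B$, let $\E(B)$ be the set of edges with an endpoint in $B$. A \emph{flow in $B$} is an antisymmetric function $f$ on the oriented edges of $\E(B)$, with $|f|\leq t$, which satisfies the node law at every vertex of $B$. The \emph{energy} in $B$ of a function $u$ is $\sum_{e\in\E(B)}t(e)|\nabla_eu|$, and its \emph{excess} is
$$\exc_f(u)=\sum_{e=\{x,y\}\in\E(B)}\Big(t(e)|u(x)-u(y)|-f(x,y)\big(u(x)-u(y)\big)\Big).$$
Every term is non-negative. We set $\exc_f(A)=\exc_f(\one_A)$. The excess is subadditive under sums of functions and under intersections of sets. If two functions agree outside $B$, the node law shows that their excesses and their energies differ by the same amount. By linear programming duality, a function that minimizes the energy given its values outside $B$ has zero excess for some flow in $B$.

\subsection{Entropy}

For a law $Q$ of finitely many capacities, $\Ent(Q)$ is its relative entropy with respect to $\PP$. Given an order on the edges, $h_e(Q)$ is the mean relative entropy of the law of $t(e)$ conditioned on the preceding capacities. Thus $\Ent(Q)=\sum_eh_e(Q)$, and the marginal of $Q$ on a set $E$ has entropy at most $\sum_{e\in E}h_e(Q)$. We shall use Pinsker's inequality and the bounds
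\begin{equation}\label{eq:ent}
\EE_Q\,g\leq\Ent(Q)+\log\EE e^g,\qquad Q(\mathcal B)\leq\frac{\Ent(Q)+\log2}{\log(1/\PP(\mathcal B))}.
\end{equation}
Conditioning on a discrete random variable increases $\Ent$, on average, by at most the Shannon entropy of that variable. The latter is at most the mean number of bits in any prefix code for it.

\section{Background and main results}
\label{sec:results}

\subsection{Background}

We need the following facts from Propositions 3.5 and 3.7, Theorem 3.8 and sections 4.4 and 4.6 of \cite{RT}.

\begin{thm}[\cite{RT}]\label{thm:RT}
Suppose that $F$ has a finite mean and that $h(n)\to\infty$. For every hyperrectangle $I$ with unit normal $v$, the ratio $\tau(nI,h(n))/\HH^{d-1}(nI)$ converges to a constant $\nu(v)$ in $L^1$, and almost surely if $0\in I$. If $h(n)/n\to0$, then $\EE\phi(nI,h(n))/\HH^{d-1}(nI)$ has the same limit. The homogeneous extension of $\nu$ is convex, and it is a norm if $F(0)<1-p_c(d)$.
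\end{thm}

The \emph{Wulff crystal} is $W=\{q\in\RR^d: q\cdot v\leq\nu(v)\text{ for all }v\}$.

\subsection{Hypotheses on the distribution}

Let $\delta$ be the infimum of the support of $F$. From now on we assume:
\begin{center}
{\bf (F1)} $\delta>0$ and the support of $F$ is bounded;\qquad {\bf (F2)} $F(\delta)<1-p_c(d)$.
\end{center}
We normalize the capacities so that they lie in $[\delta,1]$. Hypothesis {\bf (F2)} is the one under which \cite{RT} proves $\nu(v)>\delta\|v\|_1$. It holds if $F$ has no atom at $\delta$, and also for two equally likely values.

\subsection{Results}

\begin{thm}[Strict convexity]\label{thm:main}
Let $d=3$, and assume {\bf (F1)} and {\bf (F2)}. For all linearly independent $v,w\in\RR^3$,
$$\nu(v+w)<\nu(v)+\nu(w).$$
Equivalently, $W$ has a unique supporting plane at every boundary point, so its boundary is $C^1$.
\end{thm}

\begin{thm}[No corners]\label{thm:corner}
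Let $d\geq3$, and assume {\bf (F1)} and {\bf (F2)}. Then $\nu$ is not linear on any non-empty open set. Equivalently, every normal cone of $W$ has empty interior. In particular, $W$ is not a polytope.
\end{thm}

For $a\neq0$, let $\mathcal C$ be a closed unit cube centered at $0$ with two faces orthogonal to $a$. Let $A_N$ minimize $V(\partial A)$ among the sets that agree with $\{a\cdot x<0\}$ outside $N\mathcal C$.

\begin{cor}[Minimal cutsets are planar]\label{cor}
Let $d=3$, assume {\bf (F1)} and {\bf (F2)}, and fix $a\neq0$. Almost surely, for any choice of the minimizers, $\partial A_N$ lies within distance $o(N)$ of the plane $a^\perp$.
\end{cor}

This follows from Theorem \ref{thm:main} and Lemma \ref{lem:cube} below.

\begin{rem}
Some condition on $F(\delta)$ is necessary, since constant capacities give a multiple of the $\ell^1$ norm. We do not claim that {\bf (F2)} is optimal. It is used only in Lemma \ref{lem:lower}. Our proof does not cover capacities that are unbounded or approach zero, and for $d\geq4$ it does not exclude flat pieces of lower dimension.
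\end{rem}

\section{Minimal surfaces with an extreme normal}
\label{sec:surf}

We first collect standard tools in the form that we need. We then construct a stationary measure on minimal surfaces. For sets of finite perimeter we refer to \cite{Mag}, and $\vec n$ denotes the outer unit normal. In this section the constants $c,C$ depend only on $F$ and $d$.

\subsection{Stationary flows and density estimates}

\begin{lem}\label{lem:flow}
For any law on $[0,1]$ and any $q$ in its Wulff crystal, there is a flow $f_q$ in $\ZZ^d$, given by a translation covariant function of $t$, such that $\EE f_q(0,e_i)=q_i$ for all $i$.
\end{lem}

\begin{proof}
The means of the flows that are jointly stationary with $t$ form a compact convex set $W'$. Let $v$ be a unit vector, let $h=\sqrt n$, and let $\theta$ be a maximal flow for $\phi(nI,h)$, where $I\perp v$. Summation by parts gives $\sum_{x,i}\theta(x,x+e_i)v_i=2h\phi(nI,h)+O(n^{d-1})$. View $(t,\theta)$ from a uniform vertex of the cylinder and take a subsequential limit in law. By Theorem \ref{thm:RT}, we obtain $q\in W'$ with $q\cdot v=\nu(v)$. Hence $W\subset W'$. Finally, replace each flow by its conditional expectation given $t$.
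\end{proof}

\begin{lem}\label{lem:density}
Let $A$ be a ground state for some capacities in $[\delta,1]$, and let $r\geq C$. A ball of radius $r$ contains at most $Cr^{d-1}$ edges of $\partial A$, and at least $cr^{d-1}$ if it is centered on $\partial A$. If it is centered at a vertex of $A$, it contains a ball of radius $cr$ included in $A$. The same holds for $A^c$.
\end{lem}

\begin{proof}
We recall the usual argument \cite{CdlL,CDV}. The upper bound follows by removing the ball from $A$. Let $x\in A$, and let $g(r)$ be the number of vertices of $A$ within $\ell^1$ distance $r$ of $x$. Removing these vertices does not lower the energy. Together with the isoperimetric inequality, this gives $g(r)^{1-1/d}\leq C(g(r+1)-g(r))$, hence $g(r)\geq cr^d$. The same holds for $A^c$, and the relative isoperimetric inequality gives the lower bound on $\partial A$. Consequently, when a ball of radius $r$ is tiled by cubes of side $s$, at most $C(r/s)^{d-1}$ of them are split. If $s/r$ is small, these cubes cannot cover the part of $A$ in the ball.
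\end{proof}

We call the smaller ball in the lemma a \emph{clean ball}. If $A_n$ are ground states and $r_n\to\infty$, the sets $A_n/r_n$ have subsequential limits in $L^1_{\rm loc}$. By the lemma, such a limit and its complement are represented by open sets $E$ and $E'$ with a common boundary, which equals the reduced boundary up to an $\HH^{d-1}$-null set. Every compact subset of $E'$ is eventually disjoint from $A_n/r_n$, and limits of points of $A_n^c/r_n$ belong to $\overline{E'}$. The symmetric statements hold for $E$.

\subsection{Good environments}

Consider the following two kinds of conditions, at an integer scale $r$ and with a tolerance $\eps$.
\begin{itemize}
\item[(a)] Given finitely many $q_j\in W$ and smooth compactly supported $\chi_j\geq0$, with $\chi=\sum\chi_j$, every $S\subset\ZZ^d$ satisfies
$$r^{1-d}\sum_{e\in\partial S}\chi(e/r)t(e)\geq r^{-d}\sum_{x\in S}\sum_jq_j\cdot\nabla\chi_j(x/r)-\eps.$$
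\item[(b)] Given $h>0$ and a hyperrectangle $I$ with unit normal $v$, we have $\tau(rI,rh)\leq(\nu(v)+\eps)\HH^{d-1}(rI)$.
\end{itemize}
Each condition holds with probability tending to one. For (b) this is Theorem \ref{thm:RT}. For (a), bound the left side from below by the flux of $\sum\chi_jf_{q_j}$ out of $S$, and sum by parts. By the ergodic theorem, $f_{q_j}(r\,\cdot)$ converges weakly to $q_j$. Moreover, the rescaled sets for which the left side is bounded are precompact in $L^1(\{\chi>0\})$. These two facts give (a).

Each condition concerns a minimum that depends on $O(r^d)$ capacities, and changes by $O(r^{1-d})$ when one of them changes. So the bounded differences inequality improves the probability to $1-e^{-c'r}$ for large $r$, where $c'$ depends on the condition. Enumerate countable dense families of conditions (a) and (b). We call $t$ \emph{$l$-good at $0$ at scale $r$} if the first $l$ conditions of each kind hold with $\eps=1/l$, both for $t$ and for its image under $x\mapsto-x$. Goodness at another vertex is defined by translation. For large $r$,
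\begin{equation}\label{eq:good}
\PP(t\text{ is not $l$-good at $0$ at scale }r)\leq e^{-c_lr}.
\end{equation}
The next lemma is a version of the homogenization results in \cite{ACR,CT}.

\begin{lem}\label{lem:limit}
Let $r_n,l_n\to\infty$, and let $t^n$ be $l_n$-good at $0$ at scale $r_n$. Suppose that the functions $w_n(r_n\,\cdot)$ are locally uniformly bounded and converge to $w$ in $L^1_{\rm loc}$. Let $\chi\geq0$ be smooth with compact support.
\begin{itemize}
\item[(i)] We have $\liminf r_n^{1-d}\sum_e\chi(e/r_n)t^n(e)|\nabla_ew_n|\geq\int\chi\,\nu(Dw)$.
\item[(ii)] Let $f_n$ be a flow for $t^n$ in the ball of radius $l_nr_n$, with $\exc_{f_n}(w_n)=o(r_n^{d-1})$. Then every weak limit $\sigma$ of $f_n(r_n\,\cdot)$ is divergence free, takes its values in $W$, and satisfies $\int\chi\,\nu(Dw)=\int w\,\sigma\cdot\nabla\chi$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), apply (a) to the level sets of $w_n$, pass to the limit, and take the supremum over $(q_j,\chi_j)$ with $\sum\chi_j\leq\chi$.

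For (ii), the flux of $f_n$ through $r_nI$ is at most $\tau(r_nI,r_nh)+O(r_n^{d-2})$. The rescaled flux is Lipschitz under translations of $I$. So (b) gives $\sigma\cdot v\leq\nu(v)$ almost everywhere, for a dense set of $v$. Next, (i) and summation by parts give $\int\chi\,\nu(Dw)\leq\int w\,\sigma\cdot\nabla\chi$. Conversely, if a divergence free field $\sigma$ takes its values in a compact convex set $W_0$, then mollifying $\sigma$ shows that, for every $w\in BV_{\rm loc}$,
\begin{equation}\label{eq:pair}
\int w\,\sigma\cdot\nabla\chi\leq\int\chi\,\max_{q\in W_0}q\cdot(-Dw).
\end{equation}
We conclude by taking $W_0=W$.
\end{proof}

By (\ref{eq:pair}), the function $w$ in (ii) minimizes $\int\nu(Dw)$ under compactly supported modifications.

\subsection{A stationary measure on surfaces}

The \emph{status} of a region records whether it is contained in $A$, disjoint from $A$, or split by $A$. Let $\Pi$ be a parallelepiped whose widths all exceed a large constant. In affine coordinates in which $\Pi=[-1,1]^d$, the \emph{boxes of level $j$} are the sets $2^j(\Pi+z)$, $z\in\ZZ^d$.

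\begin{lem}\label{lem:code}
Suppose that neither $A$ nor $A^c$ has a finite component. Fix a family of translates of $\Pi$ with bounded overlap, contained in a large dilate $\mathcal R$ of a given parallelepiped. Their statuses can be coded with $CN_0+O(1)$ bits, where $N_0$ is the number of split boxes of level $0$ in $10\mathcal R$. The term $O(1)$ does not depend on the dilation factor.
\end{lem}

\begin{proof}
Suppose that a box of level $j$ is split. Then $A$ and $A^c$ both cross each of the first $2^j$ concentric shells of boxes of level $0$ around it. Adjacent boxes overlap, so each shell contains a split box. Hence at most $C2^{-j}N_0$ split boxes of level $j$ meet $\mathcal R$, as long as boxes of this level are small compared with $\mathcal R$. List the statuses of the $O(1)$ boxes of the last such level. Then go down one level at a time, listing only the statuses of the boxes contained in split boxes. Finally, every translate of $\Pi$ lies in a box of level $2$.
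\end{proof}

Let $a$ be an extreme point of the unit ball $\{\nu\leq1\}$. We use extremality through the following fact. If $\lambda$ is a finite measure on the unit sphere and $s>0$, then
\begin{equation}\label{eq:extreme}
\int\vec n\,d\lambda=sa\ \text{ and }\ \int\nu(\vec n)\,d\lambda\leq s\quad\Longrightarrow\quad\vec n=a/|a|\quad\lambda\text{-a.e.}
\end{equation}

\begin{lem}\label{lem:cube}
Almost surely, $\partial A_N$ lies within distance $o(N)$ of $a^\perp$, its capacity in $N\mathcal C$ is $(1/|a|+o(1))N^{d-1}$, and only $o(N^{d-1})$ of its edges are within distance $\sqrt N$ of the boundary of $N\mathcal C$.
\end{lem}

\begin{proof}
The upper bound on the capacity follows from Theorem \ref{thm:RT}. By (\ref{eq:good}) and the Borel--Cantelli lemma, Lemma \ref{lem:limit}(i) applies to any subsequential limit $E$ of $A_N/N$. Since $E$ agrees with the half-space outside $\mathcal C$, the integral of $\vec n$ over its reduced boundary in $\mathcal C$ is $a/|a|$. The integral of $\nu(\vec n)$ is at most $1/|a|$. By (\ref{eq:extreme}), $E$ is the half-space. Lemma \ref{lem:limit}(i), with $\chi$ supported in the interior of $\mathcal C$, now gives the last two assertions. The first follows from the volume bound in the proof of Lemma \ref{lem:density}. That bound applies to $A_N$ above the hyperplane and to $A_N^c$ below it, because the modifications it uses respect the boundary condition there.
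\end{proof}

\begin{prop}\label{prop:mu}
There is a $\sigma$-finite measure $\mu_a$ on pairs $(t,A)$, where $A\notin\{\emptyset,\ZZ^d\}$ is a ground state for $t$, with the following properties.
\begin{itemize}
\item[(M1)] It is invariant under translations of $\ZZ^d$ and under $(t,A)\mapsto(t(-\,\cdot),-A^c)$.
\item[(M2)] We have $\int(\one_A(x)-\one_A(x'))\,d\mu_a=a\cdot(x'-x)$.
\item[(M3)] We have $\int\sum_it(\{0,e_i\})|\one_A(0)-\one_A(e_i)|\,d\mu_a=1$. The event that $A$ splits a given ball of radius $r\geq1$ has measure at most $Cr$.
\item[(M4)] For every $\Pi$ as above, the law of the capacities of $\E(\Pi)$ under $\mu_a(\,\cdot\mid A\text{ splits }\Pi)$ has entropy at most $C$.
\item[(M5)] Let $\eta>0$. Outside an event of measure $o(r)$, there is $y\in[-\infty,\infty]$ such that $\{a\cdot x<y\}\subset A\subset\{a\cdot x<y+\eta r\}$ within the ball of radius $r$ around $0$.
\end{itemize}
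\end{prop}

\begin{proof}
Let $\mu^N$ be $|a|N^{1-d}$ times the sum, over $x\in N\mathcal C$, of the laws of $(t,A_N)$ seen from $x$. The event that $A$ splits a given finite set is compact and open, and its measure is bounded in $N$. Let $\mu_a$ be a subsequential vague limit, averaged with its image under the reflection in (M1). By Lemma \ref{lem:cube} the boundary of $N\mathcal C$ is negligible. This gives the ground state property, (M1), the identity in (M3) and, by telescoping, (M2). The bound in (M3) follows from that identity and Lemma \ref{lem:density}.

For (M4), choose a sublattice of index at most $C|\Pi|$ whose translates of $\E(\Pi)$ are disjoint. For one of its cosets, let $\mathcal D$ be the set of its points $x\in N\mathcal C$ such that $A_N$ splits $x+\Pi$. By Lemma \ref{lem:code}, for large $N$ in the subsequence, the Shannon entropy of $\mathcal D$ is at most
$$CN^{d-1}\mu_a(A\text{ splits }\Pi)/|\Pi|.$$
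Here the boxes split by the hyperplane outside $N\mathcal C$ are accounted for, because by (M2) the measure $\mu_a(A\text{ splits }\Pi)$ is at least the oscillation of $a\cdot x$ over the vertices of $\Pi$. Since $t$ has law $\PP$, the same quantity bounds the mean entropy of $t$ given $\mathcal D$. By superadditivity and convexity of $\Ent$, it therefore bounds
$$\sum_x\PP(x\in\mathcal D)\,\Ent\big(\text{law of $t$ on $\E(x+\Pi)$ given }x\in\mathcal D\big).$$
Sum over the cosets, and use convexity and lower semicontinuity of $\Ent$.

For (M5), restrict $\mu_a/r$ to the event that $A$ splits the ball of radius $3r$. Its mass stays between two positive constants. By (M4), (\ref{eq:ent}) and (\ref{eq:good}), the environments that are not $l$-good at scale $r$ have vanishing mass, for each $l$. Let $\lambda$ be a subsequential limit of the distribution of $A/r$. For $\chi\geq0$ supported in the ball of radius $3$, Lemma \ref{lem:limit}(i), Fatou's lemma, (M2) and (M3) give
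$$\int d\lambda(E)\int_{\partial E}\chi\,\nu(\vec n)\leq\int\chi,\qquad\int d\lambda(E)\int_{\partial E}\chi\,\vec n=a\int\chi.$$
By (\ref{eq:extreme}), almost every $E$ agrees in this ball with a half-space of outer normal $a/|a|$. The convergence described after Lemma \ref{lem:density} gives (M5).
\end{proof}

\section{The cost of pushing a surface}
\label{sec:push}

We now suppose that one of the two theorems fails. We define $\kappa$, show that it controls changes of measure, and bound it from below.

\subsection{The setting}

We have linearly independent extreme points $a_1,\dots,a_k$ of $\{\nu\leq1\}$, and $p\in W$ with $p\cdot a_i=1$ for all $i\leq k$. There are two cases.
\begin{itemize}
\item \emph{Corner case.} If Theorem \ref{thm:corner} fails, the unit ball has a face of dimension $d-1$, and we can take $k=d$.
\item \emph{Edge case.} If Theorem \ref{thm:corner} holds and Theorem \ref{thm:main} fails, then $d=3$ and the unit ball has a face which is a segment $[a_1,a_2]$. We take $k=2$, and let $a_3$ be a unit vector orthogonal to $a_1$ and $a_2$. There is no larger proper face. So, for every $q\in W$ with $q\cdot(a_1+a_2)=2$,
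\begin{equation}\label{eq:face}
q\cdot\vec n=\nu(\vec n)\quad\Longrightarrow\quad\vec n\in\RR_+a_1+\RR_+a_2.
\end{equation}
\end{itemize}
Constants may now depend on the $a_i$. A \emph{scale} is a pair of large integers $H\leq L$, with $L=H$ in the corner case. Its coordinates are
$$X_i=\frac{a_i\cdot x}{H}\quad(i\leq k),\qquad X_3=\frac{a_3\cdot x}{L}\quad\text{in the edge case}.$$
The \emph{height} is $Y=X_1+\dots+X_k$. We put $|X'|=\max_{j\geq2}|X_j|$ and $\|x\|=\max(|Y|,|X'|)$, and write $B(x,\rho)$ for the balls of this norm. \emph{Grid points} are the points with integer coordinates $X_j$. A \emph{cell} is a translate of $\{\max_j|X_j|\leq1\}$. We partition the edges into \emph{blocks} according to the grid point nearest to their midpoint in these coordinates, and order them block by block. We write $h_b(Q)=\sum_{e\in b}h_e(Q)$. Rounding a point to a vertex changes its coordinates by only $O(1/H)$.

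Let $\mu_i=\mu_{a_i}/H$. By (M5), for each fixed $\rho$, outside an event of $\mu_i$-measure $o(1)$ as $H\to\infty$, there is $y\in[-\infty,\infty]$ such that
\begin{equation}\label{eq:flat}
\{X_i<y\}\subset A\subset\{X_i<y+1\}\quad\text{within the Euclidean ball of radius $\rho H$ around $0$.}
\end{equation}
By (M3), the part of this event where $|y|\leq s$ has measure at most $Cs$, for $1\leq s\leq c\rho$. By (M2), for two regions $U,U'$ and vertices $x\in U$, $x'\in U'$,
\begin{equation}\label{eq:plate}
\mu_i(U\subset A,\ U'\subset A^c)\geq X_i(x'-x)-\mu_i(A\text{ splits }U)-\mu_i(A\text{ splits }U').
\end{equation}

\subsection{Moves}

A \emph{move} consists of three bounded regions: a base, a target, and a domain containing the target. Its \emph{cost} is
$$G=\max_{S\supset\text{base}}\ \min\big\{V(\partial(S\cup D))-V(\partial S):\ D\subset\text{domain},\ S\cup D\supset\text{target}\big\}.$$
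It is non-negative and depends only on the edges touching the domain. Fix an integer $M\geq4$, to be chosen later in terms of $F$ and the $a_i$ only. The \emph{elementary move} centered at $0$ has
$$\text{base }\{-M\leq Y\leq0,\ |X'|\leq M\},\quad\text{target }\{0\leq Y\leq1,\ |X'|\leq1\},\quad\text{domain }B(0,M).$$
Let $G_x$ be the cost of its translate by $x\in\RR^d$, and define
$$\kappa=\kappa(H,L)=\sup_x\|G_x\|_\psi,\qquad\text{where }\|G\|_\psi=\inf\{s>0:\EE e^{|G|/s}\leq2\}.$$
Reflecting the three regions through the center, and applying the move to $S^c$, pushes $S$ downward. We also call these reflected moves elementary. By symmetry their costs have norm at most $\kappa$.

\begin{lem}\label{lem:enclose}
Let $f$ be a flow in a region containing the domain of a move. Suppose that a set $\Gamma$ contains the target, and that the components of $\Gamma\setminus\mathrm{base}$ meeting the target lie in the domain. Then $G\leq\exc_f(\Gamma)$.
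\end{lem}

\begin{proof}
Let $D$ be the union of these components, and let $S$ contain the base. An edge leaving $S\cup D$ leaves $S$ or leaves $\Gamma$. Thus $\exc_f(S\cup D)\leq\exc_f(S)+\exc_f(\Gamma)$.
\end{proof}

\begin{lem}\label{lem:compose}
Let $s\leq s'$ be positive integers, equal in the corner case, and let $G'_x$ be the elementary cost at scale $(sH,s'L)$. Then $G'_x$ is at most a sum of $N=N(s,s',M)$ elementary costs at scale $(H,L)$. Suppose moreover that for every $x$ there is $Z_x\geq0$ with
$$\|Z_x\|_\psi\leq z,\qquad\PP(G'_x>\kappa+Z_x)\leq2^{-N}.$$
Then $\kappa(sH,s'L)\leq C_0\kappa+z$, where $C_0=1+2(2M+2)^d$ does not depend on $s,s'$.
\end{lem}

\begin{proof}
Fill $s$ layers of height one in succession, with moves centered on the grid translated by $x$. Each layer loses $M-1$ in half-width. Starting from the half-widths $sM$ and $s'M$, we finish with at least $s$ and $s'$. All the domains used lie in the large domain.

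Let $\Sigma$ be the sum of the costs used. They can be divided into $g=(2M+2)^d$ classes of independent variables, so H\"older's inequality gives $\EE e^{\Sigma/(g\kappa)}\leq2^N$. Let $\mathcal B=\{G'_x>\kappa+Z_x\}$. By Cauchy--Schwarz, $\|\Sigma\one_{\mathcal B}\|_\psi\leq2g\kappa$. Finally, $G'_x\leq\kappa+Z_x+\Sigma\one_{\mathcal B}$.
\end{proof}

\subsection{Changes of measure}

In this subsection constants may depend on $M$. Let $\mathbf e$ be the vector with $Y=1$ and $|X'|=0$. Write $x'\preceq x$ if $Y(x-x')\geq|X'(x-x')|/(2M)$. Let $\BB=B(0,n)$, and let $\mathbf E$ be the set of edges with both endpoints in $\BB$. A \emph{corridor} is a pair $Z^-\subset Z^+$ of subsets of $\BB$, closed downward in $\BB$ for $\preceq$, such that $(Z^-+(2M+8)\mathbf e)\cap\BB\subset Z^+$. Its minimal cut is
$$T(t)=\min\{V(\partial S\cap\mathbf E):Z^-\subset S\subset Z^+\}.$$

\begin{lem}\label{lem:avoid}
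Let $b$ be a grid point and $D\geq M+4$ an integer, with $b-D\mathbf e\in Z^-$, $b+D\mathbf e\notin Z^+$ and $B(b,10MD)\subset\BB$. If $t,t'$ differ only on the block of $b$, then
$$|T(t)-T(t')|\leq\sum_G\big(G(t)+G(t')\big),$$
where the sum is over the elementary moves centered at grid points of $B(b,5MD)$.
\end{lem}

\begin{proof}
Take $b$ as origin. Either $(M+4)\mathbf e\in Z^+$ or $-(M+4)\mathbf e\notin Z^-$. In the first case, start from a minimizer for $t$. For $j=3D,3D-1,\dots,-2$, apply the upward moves centered at the grid points with $Y=-j$ and $|X'|\leq(j+4)M$. Each base lies in the union of $Z^-$ and the earlier targets. Each domain lies below $(M+4)\mathbf e$ for $\preceq$, hence in $Z^+$. The resulting set is admissible and contains $B(0,2)$, so its capacity is the same for $t$ and $t'$. In the second case use downward moves. Then exchange the roles of $t$ and $t'$.
\end{proof}

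\begin{lem}\label{lem:change}
Let $T$ be a function of finitely many blocks. Suppose that for each block $b$ there are $\beta_b\geq0$ and a finite list $\mathcal M_b$ of elementary moves such that
$$|T(t)-T(t')|\leq\beta_b+\sum_{G\in\mathcal M_b}\big(G(t)+G(t')\big)$$
whenever $t,t'$ differ only on $b$. Then for every law $Q$ and every $y\geq1$,
$$|\EE T-\EE_QT|\leq\sum_b\Big[\beta_b+2\kappa\sum_{G\in\mathcal M_b}\Big(y\sqrt{h_b(Q)}+h(G)+2e^{-y}\Big)\Big],$$
where $h(G)$ is the sum of $h_{b'}(Q)$ over the blocks on which $G$ depends.
\end{lem}

\begin{proof}
Let $Q_b$ be the law that follows $Q$ up to block $b$ and $\PP$ afterwards. By Pinsker's inequality, $Q_b$ and its predecessor can be coupled so that they differ only on $b$, and with probability at most $\sqrt{h_b(Q)}$. Under either law, (\ref{eq:ent}) shows that $(G/\kappa-y)_+$ has mean at most $h(G)+2e^{-y}$. Use $G\leq y\kappa+(G-y\kappa)_+$ and sum over $b$.
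\end{proof}

\begin{lem}\label{lem:lower}
At every scale, $\kappa(H,L)\geq c\sqrt{H^{d-3}L}\geq c\sqrt L$.
\end{lem}

\begin{proof}
By {\bf (F2)}, choose $\delta<\delta''<\delta'$ with $F(\delta')<1-p_c(d)$. Put $\eta=(H^{d-1}L)^{-1/2}$. Independently for each edge, with probability $\eta$, replace $t(e)$ by its minimum with an independent capacity conditioned to be at most $\delta''$. The density of the new one-edge law is $1+O(\eta)$. So the resulting product law $Q$ has $h_b(Q)\leq C$.

Consider the corridor $Z^\pm=\BB\cap\{Y\leq\pm(M+4)\}$. Only $O(n^{d-1})$ blocks affect $T$, and $O(n^{d-2})$ of them are near the boundary of $\BB$. The last two lemmas give, as $n\to\infty$,
$$\EE T-\EE_QT\leq C\kappa n^{d-1}+o(n^{d-1}).$$
On the other hand, the capacities $\one_{t(e)>\delta'}$ have a positive flow constant. Lemma \ref{lem:flow} gives a stationary flow for them with positive mean flux through $\{Y=0\}$. Its flux through any cut of the corridor is the same, up to $o(n^{d-1})$. Therefore a minimal cut for $t$ has, on average, at least $cH^{d-2}Ln^{d-1}$ edges of capacity greater than $\delta'$. Evaluating this cut in the modified environment gives $\EE T-\EE_QT\geq c\eta H^{d-2}Ln^{d-1}$.
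\end{proof}

\section{Planting surfaces}
\label{sec:plant}

We show that surfaces with different extreme normals, in prescribed positions, are typically almost saturated by a single flow.

\subsection{Statement}

For $i\leq k$, let $i'=2$ if $i=1$, and $i'=1$ otherwise. For an integer $K$, the \emph{rod} of type $i$ is
$$\Pi_i=\{|X_{i'}|\leq K,\ |X_j|\leq1\text{ for }j\neq i'\}.$$
Its long direction is tangent to $a_i^\perp$. A scale is \emph{$(m,K)$-straight} if $\mu_i(A\text{ splits }x+\Pi_i)\leq m$ for all $x$ and all $i\leq k$.

A \emph{pattern} in $B(0,\rho)$ is a collection $\A$ of sets that split $B(0,\rho)$, such that membership in $\A$ is determined by $A\cap B(0,\rho)$. It is \emph{persistent} if, for some type $i\leq k$,
$$\mu_i(A-z\in\A\text{ for every vertex }z\in\Pi_i)\geq1.$$

\begin{prop}\label{prop:plant}
Given $m,\rho,J$ and $\eps>0$, the following holds for all sufficiently large $K$, at every $(m,K)$-straight scale.
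\begin{itemize}
\item[(i)] Let $\A_1,\dots,\A_J$ be persistent patterns in $B(0,\rho)$. With $\PP$-probability at least $1-\eps$, there are a flow $f$ in $B(0,\rho)$ and sets $A_j\in\A_j$ with $\sum_j\exc_f(A_j)\leq\eps\kappa$.
\item[(ii)] Suppose that $\rho\geq\rho_0(m)$. Let $\mathcal G$ be an event determined by the capacities in $B(0,\rho)$, with $\PP(\mathcal G^c)\leq1/K$. Outside an event of $\mu_i$-measure at most $\eps$, every $A$ that splits $B(0,\rho)$ has this property: there are capacities $t'\in\mathcal G$, a flow $f$ for $t'$ in $B(0,\rho)$ and a function $u$ such that
$$|u+Y|\leq\rho^{2/3}\text{ on }B(0,\rho),\qquad\exc_f(u)+\exc_f(A)\leq\eps\kappa,$$
the excesses being computed with $t'$.
\end{itemize}
\end{prop}

We first explain how to merge several environments.

\begin{lem}\label{lem:min}
Let $Q_j$ be finitely many laws of finite entropy on the same finite ordered set of edges. There is a coupling of environments $t^j$ with laws $Q_j$, and of an environment $t^*\leq\min_jt^j$ whose law $Q^*$ satisfies $h_e(Q^*)\leq\sum_jh_e(Q_j)$ for all $e$.
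\end{lem}

\begin{proof}
If there is no $Q_j$, take $Q^*=\PP$. Otherwise, lift each $Q_j$ through the quantile function of $F$. This preserves $h_e$, so we may suppose that $F$ is uniform on $[0,1]$. Sample the edges in order, applying all the conditional quantile functions to one new uniform variable at each step. Let $t^*=\min_jt^j$. Given the past, the distribution function of $t^*(e)$ is the maximum of those of the $t^j(e)$. So its density agrees at almost every point with one of their densities. The relative entropy of a density $g$ is the integral of the non-negative function $g\log g-g+1$, which gives the inequality conditionally on the past. Forgetting part of the past, and returning to the law $F$, can only decrease the left side.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plant}}

Constants $C$ may now depend on $M,m,\rho,J$, but not on $K,H,L,n$. We let $n\to\infty$ with all other parameters fixed.

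\medskip\noindent\emph{Step 1: the planted environment.}
For each $i\leq k$, take an independent Poisson process whose intensity is $\mu_i$ restricted to the event that $A$ splits $B(0,3n)$. We call its points \emph{copies} of type $i$. Cover space by the translates of $\Pi_i$ centered at the vertices nearest to the grid points with $X_{i'}\in K\ZZ$. We call these translates rods as well. Of a copy of type $i$ we keep only the following \emph{record}:
\begin{itemize}
\item its type, and the status of each rod of type $i$ meeting $B(0,2n)$;
\item for each such rod meeting $\BB$ and each pattern, whether the pattern occurs at all vertices of the rod.
\end{itemize}
The answer in the second item can be positive only near a split rod. By Lemma \ref{lem:code} and straightness, the length of a code for the record has $\mu_i$-integral at most $Cn^d/K+o(n^d)$. Let $Q_j$ be the conditional law of the environment of copy $j$ on $\E(B(0,3n))$, given its record. The mean number of copies is $O(n)$, so (M4) gives
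\begin{equation}\label{eq:total}
\EE\sum_j\Ent(Q_j)\leq Cn^d/K+o(n^d).
\end{equation}
Given the records, construct $t^j$ and $t^*$ by Lemma \ref{lem:min}. Then sample $A_j$ from its conditional law given $t^j$ and its record. The records form a Poisson process, and each pair $(t^j,A_j)$ has its original conditional law given the records. The pairs themselves are no longer independent. Since $t^*\leq t^j$, (M3) gives
\begin{equation}\label{eq:upper}
\EE\sum_j\sum_{e\in\partial A_j\cap\mathbf E}t^*(e)\leq k|\BB|/H,
\end{equation}
where $|\BB|$ is the number of vertices of $\BB$.

\medskip\noindent\emph{Step 2: corridors.}
Let $u=\sum_j\one_{A_j}$. To each unit cube centered at a grid point, assign a rod of each type that contains it. For $x$ in this cube, let $u^-(x)$ count the copies that contain the assigned rod of their type, and let $u^+(x)$ count those that meet it. These functions depend only on the records, and $u^-\leq u\leq u^+$.

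Let $b$ be a grid point of $\BB$ and $x\in\BB$. The variable $u^\pm(x)-u^-(b)$ is a difference of two independent Poisson variables. Their total intensity is at most $C(1+\|x-b\|)$, because a contributing copy splits some rod in a chain from $b$ to $x$. By (M2), its mean is $-Y(x-b)+O(m)$. Poisson tail bounds show that
$$D_b=1+\sup_{x\in\BB,\,\pm}\Big(|u^\pm(x)-u^-(b)+Y(x-b)|-\frac{\|x-b\|}{4M}\Big)_+$$
satisfies $\PP(D_b>s)\leq Ce^{-cs}$. Adding one record changes $D_b$ by at most one. The same bounds show that, if $\rho\geq\rho_0(m)$ and $B(z,\rho)\subset\BB$,
\begin{equation}\label{eq:regular}
\PP\Big(\sup_{x\in B(z,\rho),\,\pm}|u^\pm(x)-u^-(z)+Y(x-z)|\leq\rho^{2/3}-1\Big)\geq\frac12.
\end{equation}

Put $M'=2M+2\rho+8$ and define, for $x\in\BB$,
\begin{align*}
w^-(x)&=\min\{u^-(x''):x''\in\BB,\ \|x''-x'\|\leq M'\text{ for some }x'\preceq x\},\\
w^+(x)&=\max\{u^+(x''):x''\in\BB,\ \|x''-x'\|\leq M'\text{ for some }x'\succeq x\}.
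\end{align*}
For each integer $l\geq1$, the sets $\{w^\pm\geq l\}$ form a corridor. Let $T$ be the sum of the minimal cuts of these corridors. By the coarea formula,
$$T(t)=\min\Big\{\sum_{e\in\mathbf E}t(e)|\nabla_ew|:\ w^-\leq w\leq w^+\Big\}.$$
Since $x'\preceq x$ implies $Y(x-x')\geq\|x-x'\|/(2M)$, we have
$$|w^\pm(x)-u^-(b)+Y(x-b)|\leq\frac{\|x-b\|}{4M}+CD_b.$$
So block $b$ affects at most $CD_b$ corridors. Lemma \ref{lem:avoid} applies to each of them with $D\leq CD_b$, unless $b$ is within distance $CD_b$ of the boundary of $\BB$.

\medskip\noindent\emph{Step 3: removing the change of measure.}
Given the records, apply Lemma \ref{lem:change} to $T$ and $Q^*$, with $y=\log K$. For the exceptional blocks near the boundary use the trivial bound. Their total contribution has mean $o(n^d)$. For the others, $\mathcal M_b$ has at most $CD_b^{d+1}$ entries. By Cauchy--Schwarz and (\ref{eq:total}),
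$$\EE\sum_bD_b^{d+1}\sqrt{h_b(Q^*)}\leq Cn^d/\sqrt K+o(n^d).$$
The terms $h(G)$ contribute at most
$$C\sum_{b,b'}\EE\Big[D_b\one_{\|b-b'\|\leq CD_b}\sum_jh_{b'}(Q_j)\Big]\leq C\,\EE\sum_j\Ent(Q_j).$$
Here we used Mecke's formula for the process of records, the effect of one added record on $D_b$, and the tail of $D_b$. Therefore, if $t$ has law $\PP$ and is independent of the records,
\begin{equation}\label{eq:detilt}
\EE T(t^*)\geq\EE T(t)-C\kappa n^d\frac{\log K}{\sqrt K}-o(n^d).
\end{equation}

We bound $T(t)$ from below with the flow $f_p$ of Lemma \ref{lem:flow}. The energy of an admissible $w$ is at least $\sum_{\{x,x'\}\in\mathbf E}f_p(x,x')(w(x)-w(x'))$. This sum depends only on the boundary values of $w$. So we may replace $w$ by $u^-$, with an error of mean $o(n^d)$. Averaging over $t$ replaces $f_p$ by the constant $p$, and we may then replace $u^-$ by $u$ with a similar error. By (M2) and $p\cdot a_i=1$,
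\begin{equation}\label{eq:lowerT}
\EE T(t)\geq k|\BB|/H-o(n^d).
\end{equation}
This is the point where the flat piece is used: the main terms of (\ref{eq:upper}) and (\ref{eq:lowerT}) agree.

\medskip\noindent\emph{Step 4: localization.}
Choose at least $cn^d$ vertices $z$ such that the balls $B(z,\rho+1)$ are disjoint and contained in $\BB$. In each $B(z,\rho)$, replace $u$ by a minimizer of the $t^*$-energy with the same outside values. By truncation, the new function lies between $w^-$ and $w^+$. Let $f_z$ be a flow for $t^*$ in $B(z,\rho)$ for which this minimizer has zero excess. Then
$$\Delta_z=\sum_j\exc_{f_z}(A_j)$$
is the total energy of the $A_j$ in this ball, minus the energy of the minimizer. So (\ref{eq:upper}), (\ref{eq:detilt}) and (\ref{eq:lowerT}) give
$$\EE\sum_z\Delta_z\leq C\kappa n^d\frac{\log K}{\sqrt K}+o(n^d).$$
The entropies of the marginals of $Q^*$ on the sets $\E(B(z,\rho))$ have sum at most $\sum_j\Ent(Q_j)$. Put $\eta=K^{-1/3}$. If $K$ is large, we can therefore fix $n$ and $z$ such that
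\begin{equation}\label{eq:local}
\EE\Delta_z\leq\eta\kappa,\qquad\EE\,d_{\rm TV}(Q^*,\PP)\leq\eta\quad\text{on }\E(B(z,\rho)).
\end{equation}

For (i), each pattern is recorded at a rod containing $z$ by some copy with probability at least $1-1/e$. By Harris' inequality, all of them are recorded with probability at least $2^{-J}$. This event depends only on the records. When it holds and $\Delta_z\leq\eps\kappa/J$, the environment $t^*$ has the property in (i), translated to $z$. By (\ref{eq:local}), the $\PP$-probability that this property fails is at most $2^J(\eta+J\eta/\eps)$. This is less than $\eps$ for large $K$.

For (ii), translate everything to $z$. Let $\mathcal B$ be the collection of sets that split the ball and lack the stated property. Let $\mathcal U$ be the event in (\ref{eq:regular}) with $\rho^{2/3}$ in place of $\rho^{2/3}-1$. Mecke's formula gives
$$\tfrac12\mu_i(\mathcal B)\leq\EE\big[\one_{\mathcal U}\,\#\{j:A_j\in\mathcal B\}\big].$$
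On $\mathcal U$, if $t^*\in\mathcal G$ and $\Delta_z\leq\eps\kappa/2$, then no $A_j$ belongs to $\mathcal B$, since we can use $t^*$, $f_z$ and $u-u^-(z)$. These two conditions fail with probability at most $1/K+\eta+2\eta/\eps$. The number of copies splitting the ball is at most the number whose record has a split rod meeting the ball. This is a Poisson variable of mean at most $C$. Cauchy--Schwarz gives $\mu_i(\mathcal B)\leq\eps$ for large $K$. \qed

\section{Proof of Theorem \ref{thm:corner}}
\label{sec:corner}

We are in the corner case, so $L=H$. By (\ref{eq:flat}), there is a constant $m$ such that, for every $K$, all large scales are $(m,K)$-straight. For $i\leq d$, let $\A_i$ be the pattern in which $A$ contains $\{\max_j|X_j|\leq d+1\}$ and avoids the plate
$$\{\ell\leq X_i\leq\ell+1,\ |X_j|\leq d\ell\text{ for }j\neq i\}.$$
Enlarge both regions by adding $\Pi_i$. Their thickness in the coordinate $X_i$ remains bounded. So, by (\ref{eq:flat}), each is split on an event of measure at most $C$ when $H$ is large, with $C$ independent of $\ell$ and $K$. By (\ref{eq:plate}), we can fix $\ell$ so that these patterns are persistent for every $K$ and all large $H$. We then fix $M\geq d\ell+2$.

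Consider an elementary move. After a lattice translation, its center is within Euclidean distance $\sqrt d$ of the origin. If $A_i\in\A_i$ for all $i$, then $\Gamma=\bigcap_iA_i$ contains the target. A path in $\Gamma$ that starts in the target and avoids the base cannot leave the simplex $\{Y>-1,\ X_i<\ell\text{ for all }i\}$. Lemma \ref{lem:enclose} and Proposition \ref{prop:plant}(i) show that, for every $\eps>0$ and all large $H$,
$$\sup_x\PP(G_x>\eps\kappa)\leq\eps.$$
Let $R=C_0^4$, $N=N(R,R,M)$ and $\eps=2^{-N}/N$. Lemma \ref{lem:compose}, with $Z_x=0$, gives $\kappa(RH,RH)\leq R^{1/4}\kappa(H,H)$ for all large $H$. Iterating this inequality contradicts Lemma \ref{lem:lower}. \qed

\section{Proof of Theorem \ref{thm:main}}
\label{sec:edge}

We are now in the edge case, and $L/H$ will be unbounded. Property (\ref{eq:flat}) controls a single slice of a long cell, whereas we need to control all of its slices. We prove in sections \ref{sec:ridge} and \ref{sec:thick} that bumps of a surface are long in the direction of the rods. In section \ref{sec:mono} we prove that they are solid. The induction on scales is in section \ref{sec:induction}. Statements about type $1$ also hold for type $2$, with $X_1$ and $X_2$ exchanged.

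\subsection{Bumps are long}
\label{sec:ridge}

\begin{lem}\label{lem:ridge}
For every $K$ there is $l$ with the following property. Let $H\geq l$, let $t$ be $l$-good at $x$ at scale $H$, and let $A$ be a ground state for $t$ with $x\notin A$. Then there is a chain $x=x_0,\dots,x_J$ in $A^c$, whose steps change $X_1$ and $X_2$ by at most one, such that
$$X_1(x_j-x)\leq1,\quad|x_j-x|\leq lH\quad\text{for all }j,\qquad\max(|X_1|,|X_2|)(x_J-x)\geq K.$$
\end{lem}

We always stop the chain as soon as the last inequality holds. Applying the lemma to $-A^c$ gives chains in $A$ along which $X_1(x_j-x)\geq-1$.

\begin{proof}
Take counterexamples with $x=0$ and $l\to\infty$, and rescale them by $H$. Let $E,E'$ be the limiting sets, and use the coordinates $z_j=a_j\cdot x/H$. Ground states have zero excess for suitable flows, so Lemma \ref{lem:limit} shows that $E$ locally minimizes $\int_{\partial E}\nu(\vec n)$. Let $U$ be a component of $E'\cap\{z_1<1/2\}$ containing a point very close to $0$. If $U$ leaves $[-K,K]^2\times\RR$, a path in $U$ yields the required chain for large $l$. Suppose therefore that $U\subset[-K,K]^2\times\RR$.

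For an interval $I$, let $U_I=U\cap\{z_3\in I\}$, and let $\Sigma_I$ be the part of the reduced boundary of $U$ in $\{z_1<1/2,\ z_3\in I\}$. Up to a null set, $\Sigma_I$ lies in the reduced boundary of $E$, and $E$ and $U$ have opposite normals there. Compare $E$ with $E\cup U_I$. On the face $z_1=1/2$ of $U_I$, the energy equals the flux of $p$. The divergence theorem thus gives, for almost every $I=(\alpha,\beta)$,
\begin{equation}\label{eq:ends}
\int_{\Sigma_I}\big(\nu(\vec n)-p\cdot\vec n\big)\leq C\,\HH^2\big(U\cap\{z_3\in\{\alpha,\beta\}\}\big),
\end{equation}
where $\vec n$ is the normal of $E$. The right side is bounded, so the integral over $\Sigma_\RR$ is finite.

Write $\vec n=\sum n_ja_j$. By (\ref{eq:face}) and compactness, for every $\omega>0$ we have $(n_2)_-\leq\omega+C_\omega(\nu(\vec n)-p\cdot\vec n)$. Each line in the direction $z_2$ that meets $U$ must leave it, and hence
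\begin{equation}\label{eq:volume}
|U_I|\leq CK\int_{\Sigma_I}(n_2)_-.
\end{equation}
The area of $\Sigma_{(j,j+1)}$ is bounded in $j$, so $|U_{(j,j+1)}|\to0$ as $|j|\to\infty$. We can then let $\alpha\to-\infty$ and $\beta\to\infty$ in such a way that the right side of (\ref{eq:ends}) tends to zero. By (\ref{eq:face}), $n_2\geq0$ almost everywhere on $\Sigma_\RR$. Now (\ref{eq:volume}) gives $|U|=0$, although $U$ is open and non-empty.
\end{proof}

\subsection{Thickness}
\label{sec:thick}

Define the \emph{thickness} $m(H,L)$ as the supremum of $\mu_i(A\text{ splits }U)$ over $i\in\{1,2\}$ and all cells $U$ of the scale $(H,L)$.

\begin{lem}\label{lem:thick}
There is $C_1\geq1$, independent of $M$, with the following properties.
\begin{itemize}
\item[(i)] For all integers $s\geq1$, we have $m(H,H)\leq C_1$, $m(H,sL)\leq C_1s\,m(H,L)$ and $m(sH,sL)\leq C_1(1+m(H,L))$. If $sH\leq L$, then $m(sH,L)\leq C_1(1+m(H,L)/s)$.
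\item[(ii)] For each $l$, if $H$ is large and $L\leq lH$, then $m(H,L)\leq C_1$.
\item[(iii)] Given $K$ and $\bar m$, suppose that $H$ is large, $L\leq e^{\sqrt H}$ and $m(H,L)\leq\bar m$. Then for $1\leq s\leq K$ and every translate $U$ of $\{|X_1|\leq s,\ |X_2|\leq K,\ |X_3|\leq1\}$,
$$\mu_1(A\text{ splits }U)\leq C_1(s+m(H,L)).$$
\end{itemize}
\end{lem}

The point of (iii) is that the bound does not depend on $K$.

\begin{proof}
(i) The first bound is (M3), and the second is a union bound. For the last one, suppose that $A$ splits $\{|X_1|,|X_2|\leq s,\ |X_3|\leq1\}$. Outside an event of measure $Cs$, it does not split the Euclidean ball of radius $CsH$ with the same center. The box then contains a vertex of the kind opposite to this ball. A clean ball near that vertex shows that at least $cs^2$ columns
$$\{|X_1-j_1|,|X_2-j_2|\leq1,\ |X_3|\leq4\},\qquad j_1,j_2\in\ZZ,$$
are split, out of $Cs^2$ possible ones. This has measure at most $Cm(H,L)$. Dividing by $s$, to pass to the normalization of the scale $(sH,L)$, gives the last bound. The third follows from the second and the last.

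(ii) This follows from (\ref{eq:flat}).

(iii) We may suppose that $K$ is large. Take $l\geq CK$ as in Lemma \ref{lem:ridge}. If $L\leq lH$, use (\ref{eq:flat}). Otherwise, stack $\lceil K/s\rceil$ lattice translates of $U$, with spacing $s$ in the coordinate $X_1$, inside $\mathcal R=\{|X_1|,|X_2|\leq3K,\ |X_3|\leq2\}$. Let $N$ be the number of them that are split.

The $\PP$-probability that $t$ fails to be $l$-good at scale $H$ at some vertex of $\mathcal R$ is at most $C_KH^2Le^{-c_lH}$. Apply (M4) and (\ref{eq:ent}) to a fixed enlargement of $\mathcal R$. This shows that the event that $\mathcal R$ is split and contains such a vertex has measure $o(1)$. We discard this event, and also the event that (\ref{eq:flat}) fails for $\rho=CK$.

With $y$ as in (\ref{eq:flat}), call a vertex \emph{misplaced} if it is in $A^c$ with $X_1<y$, or in $A$ with $X_1>y+1$. Its \emph{depth} is $\min(K,|X_1-y|)$. Let $g$ be the largest depth of a misplaced vertex of $\mathcal R$, or $0$ if there is none. Then
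$$N\leq C\one_{|y|\leq4K}+Cs^{-1}g\one_{g\geq10}.$$
Suppose that $g\geq10$, and apply Lemma \ref{lem:ridge} at a deepest vertex. The chain keeps depth at least $g-1$. It either reaches depth $K$ or travels a distance $K$ in the coordinate $X_2$. In the first case, take one clean ball of radius $cKH$ near its end. In the second, take $cK/g$ clean balls of radius $cgH$ along it, with disjoint projections on the plane $(X_1,X_2)$. In both cases the balls can be taken to consist of misplaced vertices. No vertex near $X_3=0$ is misplaced, so at least $cgK$ columns are split, out of $CK^2$ possible ones. Hence $\int g\one_{g\geq10}\,d\mu_1\leq CKm(H,L)$ on the event retained, and
$$\frac Ks\,\mu_1(A\text{ splits }U)\leq\int N\,d\mu_1\leq CK+\frac{CK}s\,m(H,L)+o(1).\qedhere$$
\end{proof}

\subsection{Bumps are solid}
\label{sec:mono}

\begin{lem}\label{lem:mono}
For every $\bar m$ there is an integer $s_0$ with the following property. Given $C_*$ and $\eps>0$, suppose that $H$ is large, $L\leq e^{\sqrt H}$, $m(H,L)\leq\bar m$ and $\kappa\leq C_*H^2$. Fix a cell. Outside an event of $\mu_i$-measure at most $\eps$, every vertex $x\notin A$ of this cell satisfies
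\begin{equation}\label{eq:mono}
x+\{s_0\leq X_1,X_2\leq5s_0,\ |X_3|\leq H/L\}\subset A^c.
\end{equation}
\end{lem}

\begin{proof}
Put $v=a_1+a_2$. We claim that the following deterministic statement holds for some $l$. Let $r\geq l$, let $t'$ be $l$-good at $0$ at scale $r$, and let $f$ be a flow for $t'$ in the ball of radius $lr$. Let $w$ satisfy $|w(x)+v\cdot x/r|\leq1/l$ in this ball. Let $A$ be a ground state for some capacities in $[\delta,1]$, with $0\notin A$ and $\exc_f(w)+\exc_f(A)\leq r^2/l$. Then $A$ avoids $\{r\leq a_1\cdot x,\ a_2\cdot x\leq5r,\ |a_3\cdot x|\leq r\}$.

To see this, take counterexamples with $l\to\infty$. Along a subsequence, Lemma \ref{lem:limit}(ii) applies to $w$ and to $\one_A$ with the same field $\sigma$. For $w$ it gives $\sigma\cdot v=\nu(v)=2$ almost everywhere. For $\one_A$, inequality (\ref{eq:pair}) with $W_0=\{q\in W:q\cdot v=2\}$ and then (\ref{eq:face}) show that the normal of the limit $E$ belongs to $\RR_+a_1+\RR_+a_2$. Thus $\one_E$ is non-increasing in the coordinates $a_1\cdot x$ and $a_2\cdot x$, and does not depend on $a_3\cdot x$. Since $0\in\overline{E'}$, the set $\{a_1\cdot x>0,\ a_2\cdot x>0\}$ is contained in $E'$. This contradiction proves the claim.

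Take $\rho=C_ls_0$, with $C_l$ large and then $s_0$ so large that $\rho^{2/3}\leq s_0/l$ and $\rho\geq\rho_0(C_1(1+\bar m))$. Translate the cell close to the origin. Let $\mathcal G$ be the event that the environment is $l$-good at scale $r=s_0H$ at all its vertices. Its probability tends to one. By Lemma \ref{lem:thick}(iii), the scale is $(C_1(1+\bar m),K)$-straight for any fixed $K$ when $H$ is large. Apply Proposition \ref{prop:plant}(ii), with $\eps$ reduced so that $\eps C_*\leq1/l$. The claim, applied at $x$ with $w=(u+Y(x))/s_0$, gives (\ref{eq:mono}).
\end{proof}

\subsection{The induction on scales}
\label{sec:induction}

We choose large constants in the order
$$C_2,\quad C_3,\quad C_4,\quad M,\quad m_*,\quad C_*,\quad\Lambda,\quad R,\quad H_0,$$
each sufficiently large in terms of the preceding ones. The constants $\Lambda$ and $R$ are powers of two. In particular, $\Lambda$ exceeds $4C_1m_*$, $2C_0$, and the integer $s_0$ of Lemma \ref{lem:mono} for $\bar m=m_*$. Call a scale \emph{admissible} if
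$$H\geq H_0,\qquad RL\leq e^{\sqrt H},\qquad\kappa(H,L)\leq C_*H^2,\qquad m(sH,sL)\leq m_*\text{ for all integers }s\geq1.$$
The scale $(H_0,H_0)$ is admissible. This follows from Lemma \ref{lem:thick}(i) and from the fact that simply adding the target to $S$ costs at most $CH_0^2$.

\begin{prop}\label{prop:step}
There is $C_\Lambda$, independent of $R$, such that every admissible scale $(H,L)$ has an admissible successor $(H',L')$ with
$$L'\geq RL,\qquad\kappa(H',L')\leq C_\Lambda\,\kappa(H,L).$$
\end{prop}

This implies Theorem \ref{thm:main}. Indeed, take $R\geq C_\Lambda^4$. After $j$ steps we have $\kappa\leq R^{j/4}\kappa(H_0,H_0)$, whereas Lemma \ref{lem:lower} gives $\kappa\geq cR^{j/2}$.

\begin{proof}[Proof of Proposition \ref{prop:step}]
All coordinates, and $\kappa$, refer to the scale $(H,L)$. We apply Proposition \ref{prop:plant}(i) with $m=C_1(1+m_*)$, $\rho=10R$, at most $100R$ patterns, and $\eps$ small in terms of $R$. This determines $K$, which we take much larger than $R$, and $H_0$ is chosen after $K$. Straightness follows from Lemma \ref{lem:thick}(iii). As in section \ref{sec:corner}, it is enough to consider moves centered within a bounded Euclidean distance of the origin. Put
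$$U_s=\{|X_1|,|X_2|\leq2\Lambda+1,\ |X_3|\leq s+1\}.$$

\medskip\noindent\emph{Case 1: the surfaces are thin, $m(H,RL)\leq C_3\Lambda$.}
We take $(H',L')=(\Lambda H,RL)$. By Lemma \ref{lem:thick}(i), all dilates of this scale have thickness at most $C_1(1+C_1(1+C_3))\leq m_*$.

Let $\ell=C_4\Lambda$. For $i=1,2$, consider the pattern in which $A$ contains $U_R$ and avoids $\{\ell\leq X_i\leq\ell+1\}\cap B(0,\rho)$. Apply Lemma \ref{lem:thick}(iii) at the scale $(H,RL)$, with $2K$ in place of $K$. Each of the two regions, enlarged by $\Pi_i$, is split on an event of measure at most $CC_3\Lambda$. By (\ref{eq:plate}) both patterns are persistent if $C_4$ is large. So, with probability at least $1-\eps$, we have sets $A_1,A_2$ realizing them and a flow $f$ for which their total excess is at most $\kappa$. The wedge
$$\Gamma=A_1\cap A_2\cap\{X_1<\ell,\ X_2<\ell\}$$
contains $U_R$, and its excess in $B(0,\rho-1)$ is at most $\kappa$.

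We cut the part of $\Gamma$ above $Y=-1$ at $X_3=\pm2R$, in one of two ways. The first is to remove two slices of bounded lattice thickness. This increases the excess by at most $CC_4^2H'^2$. The second is to apply two downward moves at the scale $(sH,sL)$, with $s=2\ell+1$, centered at $Y=2\ell$, $X_2=0$, $X_3=\pm2R$. Their bases lie in $\Gamma^c$, and their domains avoid $U_R$ because $R$ is large. By Lemma \ref{lem:compose}, their total cost has norm at most $C'_\Lambda\kappa$, where $C'_\Lambda$ does not depend on $R$.

After either operation, Lemma \ref{lem:enclose} applies to the elementary move at scale $(H',L')$, provided $M\geq3C_4$. Its cost is therefore at most $\kappa+Z$ with probability at least $1-\eps$, where $Z$ is the smaller of the two bounds on the cutting cost. Lemma \ref{lem:compose} gives
$$\kappa(H',L')\leq C_0\kappa+\min\big(CC_4^2H'^2,\ C'_\Lambda\kappa\big).$$
The right side is at most $(C_0+C'_\Lambda)\kappa$. It is also at most $C_*H'^2$, since $\Lambda^2\geq2C_0$ and $C_*$ is large.

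\medskip\noindent\emph{Case 2: the surfaces are rough, $m(H,RL)>C_3\Lambda$.}
Let $n\leq R$ be the smallest power of two with $m(H,nL)>C_3\Lambda$. By Lemma \ref{lem:thick}(i), $n\geq4$ and $m(H,nL)\leq2C_1C_3\Lambda$. We take
$$(H',L')=\big(R\Lambda H,\ R\max(n,\Lambda)L\big).$$
If $n\leq\Lambda$, this is a dilate of $(H,L)$. Otherwise it is a dilate of $(\Lambda H,nL)$, whose thickness is at most $C_1(1+2C_1C_3)$. In both cases all its dilates have thickness at most $m_*$.

Let $\ell=C_2\Lambda$. For $i=1,2$ and integers $|j|\leq8n$, consider the \emph{plate pattern} in which $A$ contains $U_1$ and avoids
$$\{\ell\leq X_i\leq\ell+1,\ |X_{i'}|\leq2\ell,\ |X_3-j|\leq1\}.$$
These patterns are persistent if $C_2$ is large, by (\ref{eq:plate}), Lemma \ref{lem:thick}(iii) and $m_*\leq\Lambda$.

Given a square in the plane $(X_1,X_2)$, say that $A$ has a \emph{wall} over it at position $\zeta$ if $A$ contains no vertex that projects into the square and has $|X_3-\zeta|\leq H/(2L)$. Let $\A^\pm$ be the pattern in which $A$ contains $U_1$ and has a wall over $[-\ell-2,\ell+2]^2$ at some position in $\pm[n,7n]$. We prove below that $\A^+$ and $\A^-$ are persistent.

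Granting this, intersect sets that realize $\A^+$, $\A^-$ and all the plate patterns. The plates and the two walls enclose the part of $U_1$ above the plane $Y=0$. So Lemma \ref{lem:enclose} applies to the move with
\begin{gather*}
\text{base }\{-\Lambda\leq Y\leq0,\ |X_2|\leq2\ell,\ |X_3|\leq8n\},\\
\text{target }\{0\leq Y\leq\Lambda,\ |X_2|\leq\Lambda,\ |X_3|\leq1\},\\
\text{domain }\{|Y|,|X_2|\leq3\ell,\ |X_3|\leq8n\}.
\end{gather*}
Thus any given translate of this move costs at most $\eps\kappa$ with probability at least $1-\eps$. If $M\geq3C_2+9$, then $2n+1$ of these translates perform an elementary move at scale $(\Lambda H,nL)$. By Lemma \ref{lem:compose}, a number of them bounded in terms of $R$ perform an elementary move at scale $(H',L')$. For small $\eps$, the second part of that lemma therefore applies between $(H,L)$ and $(H',L')$ with $Z_x=0$. It gives
$$\kappa(H',L')\leq C_0\kappa\leq C_*H'^2.$$

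\medskip\noindent\emph{Persistence of the wall patterns.}
By symmetry, suppose that type $1$ is responsible for $m(H,nL)>C_3\Lambda$. Then $A$ splits $\mathcal R=\{|X_1|,|X_2|\leq2,\ |X_3|\leq n+1\}$ on an event of $\mu_1$-measure greater than $C_3\Lambda$. Take $l$ from Lemma \ref{lem:ridge} for $100K$, with $l\geq\Lambda$. By Lemma \ref{lem:thick}(ii), $nL>lH$. After discarding an event of measure $o(1)$, we may assume three things:
\begin{itemize}
\item (\ref{eq:flat}) holds with a radius equal to a large multiple of $KH$;
\item $t$ is $l$-good at scale $H$ throughout $\mathcal R$, as in the proof of Lemma \ref{lem:thick};
\item (\ref{eq:mono}) holds at every vertex of $A^c$ with $|X_1|,|X_2|\leq500K$ and $|X_3|\leq3n$.
\end{itemize}
Put $\lambda=100\ell$. The event $|y|\leq3\lambda$ has measure at most $C\ell$. So, by the reflection in (M1), if $C_3$ is large there is an event of measure at least $C_3\Lambda/3$ on which $y>2\lambda$ and $\mathcal R$ contains a vertex of $A^c$.

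Start the chain of Lemma \ref{lem:ridge} at this vertex. It stays in $|X_3|\leq2n+1$. Let $x'$ be a point of the chain, and let $D=\lambda-X_1(x')\geq90\ell$. Iterating (\ref{eq:mono}) shows that $A$ avoids
$$x'+\{X_1,X_2\geq10s_0,\ 1/3\leq X_2/X_1\leq3,\ |X_3|\leq H/(2L)\}.$$
Hence $A$ has a wall over the square $\square_s=(\lambda,s)+[-2\ell,2\ell]^2$ for every $s\in X_2(x')+[D/2,2D]$. These intervals overlap for consecutive points of the chain, and they lie in $[-400K,400K]$. Their union has length at least $15K$. Indeed, either $D\geq10K$ at some point, or the chain travels a distance $100K$ in the coordinate $X_2$ while $D<10K$.

By the pigeonhole principle, there is therefore a deterministic $s_1\in K\ZZ$, with $|s_1|\leq400K$, for which the following holds. Let $\mathcal W$ be the event that, for every $s$ with $|s-s_1|\leq2K$, there is a wall over $\square_s$ at a position $|\zeta|\leq2n+1$. Let $x^0$ be the vertex nearest to $X=(\lambda,s_1,0)$. Since $y>2\lambda$ implies $x^0\in A$, we have
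$$\mu_1(\mathcal W,\ x^0\in A)\geq10^{-4}C_3\Lambda.$$

It remains to put the walls on a prescribed side. If $x^0\notin A$ and $\mathcal W$ fails, then $A$ splits $\{|X_1-\lambda|\leq2\ell,\ |X_2-s_1|\leq3K,\ |X_3|\leq1\}$. By Lemma \ref{lem:thick}(iii), this has measure at most $C\ell$. Let $x^\pm$ be the vertices nearest to $X=(\lambda,s_1,\mp4n)$. By (M2),
\begin{align*}
\mu_1(\mathcal W,\ x^\pm\in A)&\geq\int(\one_{\mathcal W}-\one_{x^\pm\notin A})\,d\mu_1\\
&=\int(\one_{\mathcal W}-\one_{x^0\notin A})\,d\mu_1+O(1/H)\ \geq\ 10^{-4}C_3\Lambda-C\ell.
\end{align*}
Remove the event that $A$ splits $x^\pm+U_1+\Pi_1$, which has measure at most $C\Lambda$. If $C_3$ is large in terms of $C_2$, what remains has measure at least one. On this event, $A-x^\pm-z\in\A^\pm$ for every vertex $z\in\Pi_1$. This proves persistence.

\medskip
Finally, in both cases $H'\geq4H$, $H'\leq L'$ and $RL\leq L'\leq R^2L$. So $RL'\leq e^{\sqrt{H'}}$ when $H_0$ is large, and $(H',L')$ is admissible. We take $C_\Lambda=C_0+C'_\Lambda$.
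\end{proof}

\begin{rem}
In Case 1, the number of cells needed to close a prism does not depend on its length, because the prism extends in only one direction. For $d\geq4$ and a flat segment, the prism would extend in $d-2$ directions. Closing it would take of order $R^{d-3}$ cells, whereas the analogue of Lemma \ref{lem:lower} gains only a factor $R^{(d-2)/2}$. Strict convexity for $d\geq4$ thus requires a further idea.
\end{rem}

\end{document}
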